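# Spectral SLOPE: recovery of low rank matrices at the information limit

Claude

*Autonomous unpublished manuscript*

**Key words:** Low Rank Matrix Recovery, Matrix Denoising, SLOPE, Singular Value Shrinkage, Asymptotic Minimax, Phase Transition

**Abstract.** An $n\times p$ matrix of rank $r$ has $d=r(n+p-r)$ degrees of freedom. Nuclear norm minimization needs up to $3d$ Gaussian measurements to recover it, and optimally tuned soft thresholding has denoising risk up to $3d$. We show that neither loss is necessary. We give each singular value its own penalty weight. We prove that the resulting estimator has worst case risk at most $(1+\varepsilon)d$, for all ranks simultaneously and without knowing the rank. This determines the global minimax risk of matrix denoising, which Donoho and Gavish left open. We then give a polynomial time algorithm which recovers any fixed matrix of rank $r$ from $(1+\varepsilon)d$ Gaussian measurements. It converges linearly, tolerates noise, and needs no assumption on the singular values. The results hold for every $\varepsilon>0$ and all large matrices of bounded aspect ratio.

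## 1 Introduction

Consider the matrix sensing model

$$y=A\operatorname{vec}(X)+\omega, \tag{1.1}$$

where $X$ is an unknown $n\times p$ matrix of rank at most $r$, $n\le p$, $A$ is a known $M\times np$ matrix with independent $\mathcal N(0,1)$ entries, and $\omega$ is a fixed error vector. Matrices of rank $r$ form a manifold of dimension

$$d(r):=r(n+p-r),$$

so even when $\omega=0$ a generic such matrix cannot be identified from fewer than $d(r)$ measurements.

The standard tractable method is nuclear norm minimization [20]. It succeeds when $M$ exceeds $3d(r)$ [10], and its exact threshold is known [1]. For square matrices of small rank the factor 3 is attained. The guarantees we know for nonconvex gradient methods require a large multiple of $d(r)$ (see e.g. [24]). Romanov and Gavish [21] found in simulations that message passing with optimal singular value shrinkage comes close to $d(r)$. For random signals with a known prior, the Bayes optimal error was computed in [18, 28], and message passing was studied numerically in [18]. We know of no polynomial time method proved to work for every low rank matrix with $M/d(r)$ close to one.

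Donoho, Johnstone and Montanari [14] related such thresholds to the denoising model

$$Y=X+Z, \tag{1.2}$$

where $Z$ has independent $\mathcal N(0,1)$ entries. Donoho and Gavish [13] computed the minimax risk of soft thresholding in (1.2). For the minimax risk over all estimators they obtained the asymptotic lower bound $d(r)$, leaving a gap of up to a factor 3. The best shrinker is known for fixed rank [16, 22]. For proportional rank it is known as a functional of the limiting spectrum [8, 26], but these formulas do not identify the worst case.

For sparse vectors, the exact minimax constant is attained adaptively by SLOPE [5, 25]. Brzyski, Su and Bogdan [7] extended this to groups. They split the signal into orthogonal pieces, sort the norms of the pieces, and give the $i$th largest norm its own weight. For Gaussian designs they propose, as a heuristic, to treat the problem as an orthogonal one whose noise level is recomputed recursively.

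We close the gaps above in two steps that resemble these, with singular values in place of group norms. Section 2 defines spectral SLOPE and proves that it is adaptively minimax in (1.2). The main tool is a monotonicity property of the spacings between sorted singular values. Section 3 passes from (1.2) to (1.1) by a recursion for the noise level, which works for any Lipschitz denoiser.

## 2 Spectral SLOPE

### 2.1 Formulation of the optimization problem

We write $\|\cdot\|$ for the Euclidean or Frobenius norm. Let $Y=\sum_{i=1}^n\sigma_iu_iv_i^{\mathsf T}$ be the singular value decomposition, with $\sigma_1\ge\dots\ge\sigma_n$. For $\lambda\in\mathbb R^n$, spectral SLOPE is defined by

$$\operatorname*{arg\,min}_B\Big\{\tfrac12\|Y-B\|^2+\sum_{i=1}^n\lambda_i\sigma_i(B)\Big\}. \tag{2.1}$$

By von Neumann's trace inequality, a solution is $\sum_ib_iu_iv_i^{\mathsf T}$, where $b$ is the projection of $\sigma-\lambda$ onto the cone

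$$\mathcal K:=\{b:\ b_1\ge\dots\ge b_n\ge0\}.$$

Thus, as in [7], the problem reduces to a sequence problem for the sizes of the pieces. Unlike in [7], we do not require $\lambda$ to be nonincreasing, because large singular values must be shrunk very little. Weights depending on the position in the spectrum go back to Stein [23], and penalties of the form (2.1) appear in [11].

For $K$ a power of two, let $\mathcal G_K$ be the set of odd, $K$-Lipschitz functions which vanish for $|x|\ge K$, take values in $K^{-2}\mathbb Z$ on the grid $K^{-1}\mathbb Z$, and are linear between grid points. These sets are finite and nested. Their union is uniformly dense among odd continuous functions vanishing at infinity.

For $g\in\mathcal G_K$ put

$$t_i:=\sigma_i/\sqrt n,\qquad \lambda_i:=\sqrt n\,g(t_i).$$

Denote the corresponding solution of (2.1) by $\widehat X_g$. The version without the projection, and its risk, are

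$$\eta_g(Y):=\sum_i(\sigma_i-\lambda_i)u_iv_i^{\mathsf T},\qquad R(g,X):=\mathbb E\|\eta_g(Y)-X\|^2 .$$

The map $\eta_g$ is $(K+1)$-Lipschitz. Indeed, it applies an odd Lipschitz function to the symmetric matrix $\begin{pmatrix}0&Y\\Y^{\mathsf T}&0\end{pmatrix}$, and such a function keeps its Lipschitz constant in the Frobenius norm.

For odd Lipschitz $f$, the map $Y\mapsto\sqrt n\sum_if(t_i)u_iv_i^{\mathsf T}$ has, almost everywhere, the divergence [9]

$$\operatorname{div}f=\sum_if'(t_i)+(p-n)\sum_i\frac{f(t_i)}{t_i}+\sum_{i<j}\Big[\frac{f(t_i)-f(t_j)}{t_i-t_j}+\frac{f(t_i)+f(t_j)}{t_i+t_j}\Big]. \tag{2.2}$$

### 2.2 Spacings of singular values

Define $s_i(X):=\mathbb E\,\sigma_i(X+Z)$, $s_{n+1}:=0$, and $\Delta_i(X):=s_i(X)-s_{i+1}(X)$. The following finite sample result is proved in Appendix A.

**Lemma 2.1.** *For every $X$:*

1. *$\mathbb E\|\widehat X_g-X\|^2\le R(g,X)$.*
2. *$\Delta_i(X)\ge\Delta_i(0)$ for all $i$.*
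3. *If $X$ has rank $k<n$, then $\Delta_{k+i}(X)\le\Delta_i^\circ$ for $1\le i\le n-k$, where $\Delta_i^\circ$ are the expected spacings of an $(n-k)\times(p-k)$ standard Gaussian matrix.*

Part 3 says that the lower spectrum of $Y$ is at least as crowded as that of a smaller pure noise matrix. We will see that the gain from shrinkage grows with this crowding.

### 2.3 Minimaxity when all entries are observed

**Theorem 2.2.** *For every $\varepsilon>0$ and $\gamma_0\ge1$ there are $K$ and $n_0$ such that, whenever $n_0\le n\le p\le\gamma_0n$, $1\le r\le n$ and $\operatorname{rank}X\le r$,*

$$\min_{g\in\mathcal G_K}R(g,X)\le(1+\varepsilon)\,d(r).$$

*Proof.* Suppose not. Then there is a sequence of counterexamples along which $K,n\to\infty$, $p/n\to\gamma$ and $r/n\to\rho$. It suffices to find one fixed $g\in\bigcup_K\mathcal G_K$ that satisfies the bound along a subsequence. The case $\rho=0$ is Lemma B.1, so let $\rho>0$.

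We may assume that $1-\operatorname{rank}(X)/n\to a$, where $a\ge1-\rho$. If $a=0$, then $\rho=1$ and $g=0$ gives $R=np\sim d(r)$. So let $a>0$.

*The limiting spectrum.* Put $F^{(n)}(u):=s_{n-\lfloor un\rfloor}(X)/\sqrt n$ for $u\in(0,1)$. By Helly's theorem we may assume that $F^{(n)}$ converges almost everywhere to a nondecreasing $F:(0,1)\to[0,\infty]$.

By the Marchenko–Pastur theorem, the corresponding functions for the two noise matrices in Lemma 2.1 converge to $F_1$ on $(0,1)$ and to $F_a$ on $(0,a)$. The normalization is by $n$ in both cases. Summing the inequalities of Lemma 2.1 shows that

$$F-F_1\ \text{ on }(0,1)\quad\text{and}\quad F_a-F\ \text{ on }(0,a)\quad\text{are nonnegative and nondecreasing.} \tag{2.3}$$

Let $\nu$ be the symmetrized image under $F$ of Lebesgue measure on $\{F<\infty\}$. Its mass may be less than one. The Marchenko–Pastur singular value law has a bounded density and lives on $[\sqrt\gamma-1,\sqrt\gamma+1]$. By the first part of (2.3), $\nu$ has a bounded density $\varrho$, which vanishes for $|x|<\sqrt\gamma-1$.

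*The limiting risk.* Stein's formula gives

$$R(g,X)=np+n\,\mathbb E\sum_ig(t_i)^2-2\,\mathbb E\operatorname{div}g .$$

The Gaussian Poincaré inequality gives $\operatorname{Var}t_i\le1/n$, so the random quantile function of the $t_i$ also converges to $F$ in measure. The kernel $(g(x)-g(x'))/(x-x')$ is bounded, is continuous off the diagonal, and vanishes at infinity. Hence (2.2) and bounded convergence give $R(g,X)/n^2\to\gamma-Q(g)$, where

$$Q(g):=2\iint\frac{g(x)-g(x')}{x-x'}\,d\nu\,d\nu+2(\gamma-1)\int\frac{g(x)}x\,d\nu-\int g^2\,d\nu .$$

Let

$$H(x):=\mathrm{p.v.}\!\int\frac{d\nu(x')}{x-x'},\qquad J(x):=2H(x)+\frac{\gamma-1}{x}.$$

Since $\varrho\in L^1\cap L^\infty$, the odd function $J$ belongs to $L^2(\nu)$, and $Q(g)=\int(2gJ-g^2)\,d\nu$. By density, $\sup_gQ(g)=\int J^2d\nu$.

We use two identities. The first is $\int H^2\varrho=\frac{\pi^2}3\int\varrho^3$ (see [27]); it is the imaginary part of $\int(H+i\pi\varrho)^3=0$. The second, needed only for $\gamma>1$, is

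$$\int\frac{H(x)}x\,d\nu=-\frac12\Big(\int\frac{d\nu}x\Big)^2=0,$$

where the last step uses the symmetry of $\nu$. Together they give

$$\sup_gQ(g)=\frac{4\pi^2}3\int\varrho^3\,dx+(\gamma-1)^2\int\frac{d\nu}{x^2}, \tag{2.4}$$

with the last term absent when $\gamma=1$.

*Comparison with pure noise.* By (2.3), $F$ is locally Lipschitz on $(0,a)$, with $0<F'\le F_a'$ almost everywhere and $F\le F_a$. Also $\varrho(F(u))=1/(2F'(u))$ there. Thus (2.4) is at least

$$\int_0^a\Big(\frac{\pi^2}{3F_a'(u)^2}+\frac{(\gamma-1)^2}{F_a(u)^2}\Big)du .$$

This is the value of (2.4) for the measure $\nu_a$ generated by $F_a$. For that measure the explicit Marchenko–Pastur Stieltjes transform gives $J(x)=x$ on the support. The value is therefore $\int x^2d\nu_a=a(a+\gamma-1)$.

It follows that

$$\inf_g\lim\frac{R(g,X)}{n^2}\le\gamma-a(a+\gamma-1)\le\rho(1+\gamma-\rho)=\lim\frac{d(r)}{n^2}.$$

The right side is positive, so some fixed $g$ satisfies the required bound. ∎

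The best $g$ depends on $X$, but it can be chosen from the data.

**Theorem 2.3 (adaptive minimaxity).** *For every $\varepsilon>0$ and $\gamma_0\ge1$ there is a randomized polynomial time estimator $\widehat X$, not depending on $r$, such that for all large $n$, all $n\le p\le\gamma_0n$ and all $1\le r\le n$,*

$$d(r)\le\inf_{\widetilde X}\sup_{\operatorname{rank}X\le r}\mathbb E\|\widetilde X-X\|^2\le\sup_{\operatorname{rank}X\le r}\mathbb E\|\widehat X-X\|^2\le(1+\varepsilon)\,d(r).$$

*Proof.* The lower bound is known (cf. [13]). By scale invariance the normalized minimax risk does not depend on the noise level. As this level tends to zero, the local asymptotic minimax theorem on a manifold of dimension $d(r)$ gives the bound.

For the upper bound we split the noise, as in [19]. Let $G$ be an independent copy of $Z$ and let $\delta>0$. Then $Y_1=Y+\delta G$ and $Y_2=Y-G/\delta$ are independent. Compute all $\widehat X_g$, $g\in\mathcal G_K$, from $Y_1$, rescaled to its noise level $\sqrt{1+\delta^2}$. Let $\widehat X$ be the one nearest to $Y_2$.

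Let $\mu$ be the maximum of $|\langle Y_2-X,U\rangle|$ over the normalized nonzero differences $U$ of two candidates. Then $\mathbb E\mu^2\le C(K,\delta)$. For every $g$,

$$\|\widehat X-X\|^2\le\|\widehat X_g-X\|^2+2\mu\big(\|\widehat X-X\|+\|\widehat X_g-X\|\big),$$

so $\|\widehat X-X\|\le\|\widehat X_g-X\|+2\mu$. Now apply Lemma 2.1(1) and Theorem 2.2 with a smaller $\varepsilon$, take $\delta$ small, and use $d(r)\ge p\to\infty$. ∎

### 2.4 Gaussian design

We now return to model (1.1).

**Theorem 2.4 (recovery at the information limit).** *For every $\varepsilon>0$ and $\gamma_0\ge1$ there are $c>0$, $n_0$ and a randomized algorithm with the following property. Let $n_0\le n\le p\le\gamma_0n$ and $1\le r\le n$. Let $X$ be any fixed matrix of rank at most $r$, and let*

$$M\ge(1+\varepsilon)\,r(n+p-r).$$

*Given $y$, $A$, a bound $s_0\ge\|X\|$ and an integer $T\ge1$ such that $\|\omega\|\le c\sqrt M\,2^{-T}s_0$, the algorithm returns $\widehat X$ with*

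$$\mathbb P\big(\|\widehat X-X\|\le2^{-T}s_0\big)\ge1-Te^{-cM}.$$

*It does not use $r$. Its cost is that of $O_{\varepsilon,\gamma_0}(T)$ singular value decompositions and multiplications by $A$ and $A^{\mathsf T}$.*

*Proof.* Apply Theorem 3.1 below with $N=np$, $\mathcal D=\{\eta_g:g\in\mathcal G_K\}$ and $D=(1+\varepsilon/3)d(r)$, where we may assume $\varepsilon\le1$. Condition (3.1) follows from Theorem 2.2, because scaling preserves rank. Moreover $M\ge(1+\varepsilon/2)D$ and $M\ge p\ge\sqrt N$. ∎

**Remark 2.5.** When $\omega=0$, the number $T$ may be exponentially large in $M$. In particular, a matrix with integer entries of polynomial bit length is recovered exactly by rounding. The guarantee holds for each fixed $X$, not simultaneously for all $X$. The constants depend only on $\varepsilon$ and $\gamma_0$, but they are large, and $K$ comes from a compactness argument. We make no claim about practical speed.

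## 3 Numerical algorithm

### 3.1 From denoising to recovery

In this section $x\in\mathbb R^N$ is arbitrary, and $y=Ax+\omega$ with $A$ an $M\times N$ standard Gaussian matrix. Let $\mathcal D$ be a set of at most $L$ maps $\mathbb R^N\to\mathbb R^N$, each of them $L$-Lipschitz, where $L\ge1$. Assume that, for $G$ standard Gaussian,

$$\min_{\eta\in\mathcal D}\mathbb E\|\eta(x/\tau+G)-x/\tau\|^2\le D\qquad\text{for every }\tau>0. \tag{3.1}$$

**Theorem 3.1.** *For every $\varepsilon\in(0,1]$ and $L$ there are $c,M_0>0$ such that the following holds. Suppose that $M\ge\max\{(1+\varepsilon)D,\sqrt N,M_0\}$, $s_0\ge\|x\|$ and $\|\omega\|\le c\sqrt M\,2^{-T}s_0$. Then Procedure 2 returns $\widehat x$ with $\|\widehat x-x\|\le2^{-T}s_0$, with probability at least $1-Te^{-cM}$. It uses $O_{\varepsilon,L}(T)$ evaluations of the maps in $\mathcal D$ and multiplications by $A$ and $A^{\mathsf T}$.*

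This gives a general nonasymptotic form of the sufficiency half of the relation proposed in [14]. State evolution [2, 4] covers a fixed number of iterations. Here the failure exponent does not deteriorate with the number of iterations, and this allows us to restart on the same data.

The Gaussian conditioning we use is due to Bolthausen [6] and to Bayati and Montanari [2]. Orthogonalized residuals with weighted recombination appear in the decoder of Cho and Barron [12]. Adding noise in order to reuse data is familiar from adaptive data analysis [15].

Reserve the last $m'=\lfloor\varepsilon M/4\rfloor$ rows as $(A_2,y_2)$, and denote the other $m$ rows by $(A_1,y_1)$. Then $m\ge(1+\varepsilon/2)D$ and $N\le2m^2$. Fix $\delta>0$ so small that

$$q:=\frac{(1+\varepsilon/2)^{-1/2}+4L\delta}{1-2\delta}\in(0,1),\qquad\text{and put}\qquad\tau_k:=\frac{q^k}{(1-2\delta)\sqrt m}.$$

We write $P_V$ for the orthogonal projection onto $V$ and $P_V^\perp$ for its complement.

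### 3.2 A list of candidates

Procedure 1 starts from a point $x^\circ$ with $\|x^\circ-x\|\le1$. It has two parameters, a number of steps $k_0$ and a precision $\beta$. It guesses a bounded number of scalars, and we run it for all possible guesses.

> **Procedure 1.** Put $V_0=W_0=\{0\}$. Draw independent standard Gaussian vectors $G'_0,\dots,G'_{k_0-1}$, common to all guesses. For $k=0,\dots,k_0$:
>
> 1. Guess $v_k$ in a $\beta$-net of the unit ball of $V_k$. Add $x^\circ+v_k$ to the list. If $k=k_0$, stop.
> 2. Let $w_k$ be the unit vector in the direction of $P_{W_k}^\perp\big(y_1-A_1(x^\circ+v_k)\big)$. If this vector is zero, take any unit vector orthogonal to $W_k$. Put $\xi_k=P_{V_k}^\perp A_1^{\mathsf T}w_k$.
> 3. Guess $a_k\in\beta\sqrt m\,\mathbb Z$ with $|a_k|\le3\sqrt{k_0+1}\,q^{-k_0}\sqrt m$. Put $S_k=\sum_{j\le k}a_j^2$. If $S_k<\tau_k^{-2}$, stop.
> 4. Put $Y_k=x^\circ+S_k^{-1}\sum_{j\le k}a_j(\xi_j+a_jv_j)+(\tau_k^2-S_k^{-1})^{1/2}G'_k$.
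> 5. Put $W_{k+1}=W_k+\operatorname{span}\{w_k\}$ and $V_{k+1}=V_k+\operatorname{span}\{\xi_k,\ \tau_k\eta(Y_k/\tau_k)-x^\circ:\eta\in\mathcal D\}$.

The nets are built by a fixed rule from orthonormal bases. Since $\dim V_k\le k(L+1)$, the length of the list is bounded in terms of $\varepsilon,L,k_0,\beta$ only. If the initial error bound is $s$ instead of 1, we divide $y_1$ and $x^\circ$ by $s$ and multiply the list by $s$.

**Lemma 3.2.** *There is $c_1>0$, depending only on $\varepsilon$ and $L$, with the following property. For every $k_0$, all sufficiently small $\beta$ and all sufficiently large $m$, if $x^\circ$ is fixed, $\|x^\circ-x\|\le s$ and $\|\omega\|\le\beta s\sqrt m$, then with probability at least $1-e^{-c_1m}$ the list contains a point within $2q^{k_0}s$ of $x$.*

*Proof.* Take $s=1$. Constants in $O(\cdot)$ may depend on $\varepsilon,L,k_0$, but not on $\beta$ or $m$. Put

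$$z:=x-x^\circ,\qquad e_k:=P_{V_k}^\perp z,\qquad U_k:=V_k+\operatorname{span}\{z\},\qquad U_{-1}:=\{0\}.$$

We follow the run in which $v_k$ is the net point nearest to $P_{V_k}z$, and $a_k$ is the multiple of $\beta\sqrt m$ nearest to

$$c_k^*:=\langle A_1e_k,w_k\rangle/\|e_k\|^2 .$$

We stop following it once $\|e_k\|\le q^{k_0}$. At that point $x^\circ+v_k$ is the required candidate, provided that $\beta\le q^{k_0}$.

*Conditioning.* Reveal, in this order, $A_1$ on $U_0$, then $A_1^{\mathsf T}w_0$ and $G_0'$, then $A_1$ on $U_1$, and so on. Each linear query is determined by what was revealed earlier, so the unexplored block of $A_1$ remains standard Gaussian. This has two consequences.

First, the restriction $\Gamma_k$ of $P_{W_k}^\perp A_1$ to $U_k\ominus U_{k-1}$ is conditionally a standard Gaussian matrix with $m-k$ rows and at most $L+1$ columns. Second, since $U_k=V_k\oplus\operatorname{span}\{e_k\}$,

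$$\xi_k=c_k^*e_k+g_k, \tag{3.2}$$

where $g_k$ is conditionally standard Gaussian on $U_k^\perp$.

Add to $g_k$ an auxiliary Gaussian vector in $U_k$, obtaining a standard Gaussian vector $G_k$ in $\mathbb R^N$. After the run stops, use fresh vectors. Then all $G_k$ and $G'_k$ are independent.

*The good event.* Let $\eta_k$ attain the minimum in (3.1) for $\tau=\tau_k$. Consider the following conditions.

- (E1) All singular values of all $\Gamma_k$ lie in $[(1-\delta)\sqrt m,\,2\sqrt m]$.
- (E2) $\sum_k\|G_k-g_k\|^2\le\delta^2m$.
- (E3) For all $k<k_0$ and every linear combination $\overline G$ of the $G_j$ and $G_j'$ with a unit coefficient vector,
$$\|\eta_k(x/\tau_k+\overline G)-x/\tau_k\|\le\sqrt D+2\delta\sqrt m .$$

The Gaussian blocks in (E1) have boundedly many columns, and the sum in (E2) is dominated by a $\chi^2$ variable with boundedly many degrees of freedom. So each of these conditions fails with probability at most $O(1)e^{-\delta^2m/8}$ for large $m$.

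For (E3), fix one combination. Gaussian concentration gives the bound $\sqrt D+\delta\sqrt m$, except with probability $e^{-\delta^2m/(2L^2)}$. Take a union bound over a $1/m$-net of the unit sphere in $\mathbb R^{2k_0}$, which has at most $(3m)^{2k_0}$ points. The matrix with columns $G_j,G'_j$ has norm at most $3\sqrt{k_0}\,m$, except with probability $e^{-m/2}$. Passing from the net to the sphere therefore costs at most $3L\sqrt{k_0}\le\delta\sqrt m$.

Thus, for large $m$, all three conditions hold with probability at least $1-e^{-c_1m}$, where $c_1$ does not depend on $k_0$. We work on this event. Since $W_j\subset W_k$ for $j\le k$, (E1) gives

$$\|P_{W_k}^\perp A_1v\|\le2\sqrt{(k_0+1)m}\,\|v\|\qquad\text{for }v\in U_k. \tag{3.3}$$

*The recursion.* We prove by induction that $\|e_k\|\le q^k$, which gives the lemma. The claim holds for $k=0$. Assume it for some $k<k_0$, and assume that $\|e_j\|>q^{k_0}$ for all $j\le k$.

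For $j<k$ we have $A_1^{\mathsf T}w_j\in V_k$, so $A_1e_k\perp W_k$. By (3.3), the guess $a_k$ is then in the allowed range. By (3.3) and the bound on $\omega$, the vector normalized in step 2 equals $A_1e_k+O(\beta\sqrt m)$. Hence

$$\langle A_1e_k,w_k\rangle=\|A_1e_k\|+O(\beta\sqrt m),\qquad\|P_{W_{k+1}}^\perp A_1e_k\|=O(\beta\sqrt m). \tag{3.4}$$

The same holds at all earlier steps.

For $k\ge1$, the projection of $e_k$ onto $U_{k-1}$ is $\alpha e_{k-1}$, with $\alpha=\|e_k\|^2/\|e_{k-1}\|^2$. Put $f_k:=e_k-\alpha e_{k-1}$ and $f_0:=e_0$. Then $f_k\in U_k\ominus U_{k-1}$ and

$$\frac{\|f_k\|^2}{\|e_k\|^4}=\frac1{\|e_k\|^2}-\frac1{\|e_{k-1}\|^2}, \tag{3.5}$$

with the last term omitted for $k=0$.

By (3.4) at step $k-1$,

$$A_1e_k=P_{W_k}^\perp A_1e_k=\Gamma_kf_k+O(\beta\sqrt m).$$

Therefore $a_k=\|\Gamma_kf_k\|/\|e_k\|^2+O(\beta\sqrt m)$. The sum of (3.5) over the steps telescopes. For small $\beta$, (E1) thus gives

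$$\sqrt{S_k}\ge\frac{(1-\delta)\sqrt m}{\|e_k\|}-O(\beta\sqrt m)\ge\frac1{\tau_k}.$$

In particular, the run does not stop in step 3.

By (3.2),

$$\xi_j+a_j(v_j-z)=g_j+(c_j^*-a_j)e_j+a_j(v_j-P_{V_j}z)=g_j+O(\beta\sqrt m).$$

It follows that

$$Y_k-x=\Big[\sum_{j\le k}\frac{a_j}{S_k}G_j+(\tau_k^2-S_k^{-1})^{1/2}G_k'\Big]+\sum_{j\le k}\frac{a_j}{S_k}(g_j-G_j)+O(\beta).$$

The bracket equals $\tau_k\overline G$, with $\overline G$ as in (E3). The second term has norm at most $\tau_k\delta\sqrt m$, by (E2) and the Cauchy–Schwarz inequality. So does the third term when $\beta$ is small.

The space $V_{k+1}$ contains $\tau_k\eta_k(Y_k/\tau_k)-x^\circ$. Hence

$$\|e_{k+1}\|\le\tau_k\big(\sqrt D+2\delta\sqrt m+2L\delta\sqrt m\big)\le q^{k+1}.$$

This completes the induction. ∎

### 3.3 Restarting on the same data

The output of Procedure 1 depends on $A$, so Lemma 3.2 cannot be applied to it directly. We weaken this dependence by adding noise, with a level set by a parameter $\kappa$.

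> **Procedure 2.** Put $\widehat x=0$ and $s=s_0$. Repeat $T$ times:
>
> 1. Put $\tau=\kappa s/\sqrt m$ and $Y=\widehat x+\tau G$, with $G$ a fresh standard Gaussian vector.
> 2. For each $\eta\in\mathcal D$, run Procedure 1 from $x^\circ=\tau\eta(Y/\tau)$ with error bound $\kappa s$.
> 3. Replace $\widehat x$ by the member $v$ of these lists which minimizes $\|y_2-A_2v\|$. Replace $s$ by $s/2$.

*Proof of Theorem 3.1.* Consider one repetition; its value of $s$ is deterministic. First analyze the ideal experiment $\mathbb P_0$, in which step 1 uses $Y=x+\tau G$. In this experiment $Y$ is independent of $A$.

By (3.1) and Gaussian concentration, one of the starting points is within $\tau(\sqrt D+\delta\sqrt m)\le\kappa s$ of $x$, except with probability $e^{-\delta^2m/(2L^2)}$. By Lemma 3.2, the lists then contain a point within $2u$ of $x$, where $u:=q^{k_0}\kappa s$, except with probability $e^{-c_1m}$.

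The lists have bounded length and are independent of $A_2$. Except with probability $O(1)e^{-m'/8}$, every member $v$ therefore satisfies

$$\tfrac12\sqrt{m'}\,\|v-x\|\le\|A_2(v-x)\|\le2\sqrt{m'}\,\|v-x\|.$$

If $\|\omega\|\le u\sqrt{m'}/4$, the point selected in step 3 is then within $9u$ of $x$.

Altogether, for large $m$, the new error exceeds $9q^{k_0}\kappa s$ with $\mathbb P_0$-probability at most $e^{-c_2m}$. The constant $c_2$ depends only on $\varepsilon$ and $L$, and not on $\kappa$, $k_0$ or $\beta$. We may therefore choose, in this order:

- $\kappa=\sqrt{2/c_2}$;
- $k_0$ such that $9q^{k_0}\kappa\le1/2$;
- $\beta$ small enough for Lemma 3.2;
- $M_0$ large, and $c$ small enough that both conditions on $\omega$ hold in every repetition.

Let $\mathcal B$ be the event that the new error exceeds $s/2$. Given $A$ and the earlier repetitions, the actual law of $Y$ has a density $\Lambda$ with respect to its ideal law. On the event $\|\widehat x-x\|\le s$, the conditional second moment of $\Lambda$ is

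$$\exp\big(\|\widehat x-x\|^2/\tau^2\big)\le e^{m/\kappa^2}=e^{c_2m/2}.$$

The Cauchy–Schwarz inequality gives

$$\mathbb P\big(\mathcal B,\ \|\widehat x-x\|\le s\big)=\mathbb E_0\big[\Lambda\,\mathbf 1_{\mathcal B}\,\mathbf 1_{\{\|\widehat x-x\|\le s\}}\big]\le e^{c_2m/4}\,e^{-c_2m/2}=e^{-c_2m/4}.$$

Summing over the $T$ repetitions, and decreasing $c$ if necessary, finishes the proof. ∎

## Appendix A: Proof of Lemma 2.1

None of the quantities in the lemma changes if $X$ is replaced by $\widetilde X=O_1XO_2$, with $O_1,O_2$ independent Haar orthogonal matrices. Let $Y=\widetilde X+Z$. Since $\|\widetilde X\|$ is constant, $\mathbb E[\widetilde X\mid Y]$ is the gradient of

$$Y\longmapsto\log\mathbb E_{\widetilde X}\exp\langle Y,\widetilde X\rangle .$$

This function is convex and invariant under left and right orthogonal transformations. It therefore equals $\ell(\sigma(Y))$, where $\ell$ is smooth, convex, and invariant under permutations and sign changes. The gradient of such a function maps $\mathcal K$ into $\mathcal K$. Hence

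$$\chi:=\big(\mathbb E[u_i^{\mathsf T}\widetilde Xv_i\mid Y]\big)_{i\le n}=\nabla\ell(\sigma)\in\mathcal K. \tag{A.1}$$

*Part 1.* The conditional risk of $\sum_ib_iu_iv_i^{\mathsf T}$ is $\|X\|^2-\|\chi\|^2+\|b-\chi\|^2$. By (A.1), projecting $b$ onto $\mathcal K$ cannot increase it.

*Part 2.* The map $c\mapsto\sigma_i(c\widetilde X+Z)$ is Lipschitz. For each $c$ the singular values are almost surely simple and positive, and then the derivative is $u_i^{\mathsf T}\widetilde Xv_i$. Applying (A.1) to $cX$ shows that, for almost every $c>0$, the derivative of the vector $(s_i(cX))_{i\le n}$ lies in $\mathcal K$. So every $\Delta_i(cX)$ is nondecreasing in $c\ge0$. Comparing $c=0$ with $c=1$ proves part 2.

*Part 3.* We compare $c=1$ with $c\to\infty$. In the singular bases of $X$, let $\Theta$ be its invertible $k\times k$ block. Block elimination writes $cX+Z$ as

$$E_1\operatorname{diag}\big(c\Theta+Z_{11},\ Z_{22}-Z_{21}(c\Theta+Z_{11})^{-1}Z_{12}\big)E_2,$$

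where $E_1$ and $E_2$ tend to identity matrices. Hence $\sigma_{k+i}(cX+Z)\to\sigma_i(Z_{22})$. By Weyl's inequality these singular values are at most $\|Z\|_{\rm op}$. Dominated convergence gives $\Delta_{k+i}(cX)\to\Delta_i^\circ$, and monotonicity in $c$ finishes the proof. ∎

## Appendix B: Matrices of small rank

For fixed rank and bounded singular values, the calculations below are those of [3, 16, 22]. We need them uniformly for $r=o(n)$ and for singular values of any size.

**Lemma B.1.** *Let $p/n\to\gamma$, $r\ge1$, $r/n\to0$ and $\operatorname{rank}X\le r$. For every $\varepsilon>0$ there is a fixed $g\in\bigcup_K\mathcal G_K$ such that $\limsup R(g,X)/d(r)\le1+\varepsilon$.*

*Proof.* Let $\theta_i:=\sigma_i(X)/\sqrt n$ and $x_+:=1+\sqrt\gamma$. Define $f_*=0$ on $[0,x_+]$ and

$$f_*(x):=x^{-1}\sqrt{(x^2-1-\gamma)^2-4\gamma}\qquad\text{for }x>x_+ .$$

Put $\psi:=f_*^2$. For $x>x_+$ we have $\psi(x)=x^2-2(1+\gamma)+(\gamma-1)^2/x^2$. So $\psi$ is convex and nondecreasing, and $0\le x^2-\psi(x)\le2(1+\gamma)$ for all $x\ge0$.

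For $z>x_+$ let

$$h_1(z):=\int\frac z{z^2-x^2}\,d\nu_1(x),\qquad h_2(z):=h_1(z)+\frac{\gamma-1}z,$$

where $\nu_1$ is the Marchenko–Pastur singular value law. For $\theta^2>\sqrt\gamma$ define $z=z(\theta)>x_+$ by $z^2=(\theta^2+1)(\theta^2+\gamma)/\theta^2$. The Marchenko–Pastur formula reads $zh_1(z)=1+\gamma/\theta^2$, and $zf_*(z)=\theta^2-\gamma/\theta^2$. Direct substitution gives

$$(z-h_1)(z-h_2)=\theta^2,\qquad h_1+h_2=z-f_*(z), \tag{B.1}$$

$$\theta^2-\psi(z)=\frac{(1+\gamma)\theta^2+3\gamma-\gamma^2/\theta^4}{z^2}\le1+\gamma . \tag{B.2}$$

Fix $\delta\in(0,1/2)$. Choose $g\in\bigcup_K\mathcal G_K$ such that $f(x):=x-g(x)$ vanishes on $[0,x_++\zeta]$ for some $\zeta>0$, and $\sup_{x\ge0}|f-f_*|\le\delta$. Stein's formula gives

$$\frac{R(g,X)}n=\mathbb E\sum_{i\le r}\big(\theta_i^2-\psi(t_i)\big)+\mathbb E\,\Xi, \tag{B.3}$$

where

$$\Xi:=\sum_{i\le n}\big(f(t_i)^2-2t_if(t_i)\big)+\sum_{i\le r}\psi(t_i)+\frac2n\operatorname{div}f .$$

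*The term $\Xi$.* We have $f^2-2xf=g^2-x^2$, and $\sum_{i>r}t_i^2\le\|Z\|^2/n$. Hence $|\Xi|\le C(n+\|Z\|^2)$ always. The event $\|Z\|_{\rm op}/\sqrt n>x_++\zeta/2$ has exponentially small probability, so it contributes $o(1)$ to $\mathbb E\,\Xi$.

Outside this event, $t_j\le x_++\zeta/2$ for all $j>r$. By interlacing, the empirical law of these $t_j$ tends to $\nu_1$ in probability. The pairs $i,j\le r$ contribute $O(r^2)$ to (2.2). Using (B.1), we obtain

$$\frac1n\operatorname{div}f=\sum_{i\le r}f(t_i)\big(t_i-f_*(t_i)\big)+o(r)$$

in mean. The error is uniform in the size of the $t_i$, because $f(t)/t$ is bounded and $\frac1n\sum_{j>r}t^2/(t^2-t_j^2)$ converges boundedly and uniformly on $t\ge x_++\zeta$. Thus $\Xi=\sum_{i\le r}(f-f_*)^2(t_i)+o(r)$ on this event, and

$$\mathbb E\,\Xi\le\delta^2r+o(r).$$

*The main term.* The sum $\sum_{i\le r}\psi(t_i)$ is a convex function of $Y$. Work in the singular bases of $X$. By Jensen's inequality, setting the leading $r\times r$ block of $Z$ to zero can only increase the first term of (B.3). So we may assume that

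$$\frac Y{\sqrt n}=\begin{pmatrix}\Theta&E_{12}\\E_{21}&E_{22}\end{pmatrix},\qquad\Theta=\operatorname{diag}(\theta_1,\dots,\theta_r),$$

where the blocks $E_{ij}$ have independent $\mathcal N(0,1/n)$ entries. Then $t_i\ge\theta_i$, so $\theta_i^2-\psi(t_i)\le2(1+\gamma)$ always. It is therefore enough to work on an event whose probability tends to one.

Write $\widetilde B$ for the symmetric matrix $\begin{pmatrix}0&B\\B^{\mathsf T}&0\end{pmatrix}$. After a permutation of coordinates, $\widetilde Y/\sqrt n$ has diagonal blocks $\widetilde\Theta$ and $\widetilde E_{22}$, and an off-diagonal block $\Omega$ formed from $E_{12}$ and $E_{21}$. For $z>\|E_{22}\|_{\rm op}$, take the Schur complement. The number of $t_i$ above $z$ equals the number of positive eigenvalues of

$$\widetilde\Theta-z+\Sigma(z),\qquad\Sigma(z):=\Omega^{\mathsf T}(z-\widetilde E_{22})^{-1}\Omega. \tag{B.4}$$

For every fixed $\zeta'>0$ we claim that

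$$\sup_{z\ge x_++\zeta'}z\,\big\|\Sigma(z)-\operatorname{diag}\big(h_2(z)I_r,\ h_1(z)I_r\big)\big\|_{\rm op}\longrightarrow0 \tag{B.5}$$

in probability. To see this, expand $z\Sigma(z)=\sum_kz^{-k}\Omega^{\mathsf T}\widetilde E_{22}^k\Omega$. With probability tending to one, $\|\Omega\|_{\rm op}$ is bounded and $\|E_{22}\|_{\rm op}\le x_++\zeta'/2$, so the series converges uniformly at a geometric rate.

For each fixed $k$, apply the Hanson–Wright inequality [17] together with a net of the unit sphere in $\mathbb R^{2r}$. Since $r=o(n)$, the matrix $\Omega^{\mathsf T}\widetilde E_{22}^k\Omega$ is within $o(1)$, in operator norm, of its conditional mean given $E_{22}$. These means are block scalar, and the Marchenko–Pastur theorem identifies their limits. This proves (B.5).

Now suppose that $\theta_i^2\ge\sqrt\gamma+2\delta$. Put $\theta'^2:=\theta_i^2-\delta$ and $z:=z(\theta')$. Then $z\ge x_++\zeta'$, with $\zeta'$ depending only on $\delta$ and $\gamma$. By (B.5), the matrix (B.4) dominates the direct sum over $j\le r$ of the blocks

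$$\begin{pmatrix}-(z-h_2)-o(1)/z&\theta_j\\\theta_j&-(z-h_1)-o(1)/z\end{pmatrix},$$

where $o(1)$ is uniform in $i$. Since $0<z-h_1,\,z-h_2\le z$, (B.1) shows that the product of the diagonal entries is at most $\theta'^2+o(1)$. This is smaller than $\theta_j^2$ for every $j\le i$.

So at least $i$ blocks have a positive eigenvalue, which means that $t_i>z(\theta')$. By (B.2),

$$\theta_i^2-\psi(t_i)\le1+\gamma+\delta .$$

If instead $\theta_i^2<\sqrt\gamma+2\delta$, the same bound holds trivially.

Substituting both estimates in (B.3) gives

$$R(g,X)\le nr\big(1+\gamma+\delta+\delta^2+o(1)\big).$$

Since $d(r)\sim nr(1+\gamma)$, taking $\delta$ small finishes the proof. ∎
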